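\documentclass[11pt,a4paper]{article}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsmath,amsthm,booktabs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\intr}{int}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Convergence analysis of optimal cubature for analytic functions via sphere packings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, with the exact leading constant, how many nodes a cubature formula with positive weights needs in order to integrate all functions that are analytic in a tube around $\R^d$ and have a prescribed single or double exponential decay. Gaussian integrals of bounded analytic functions are the model case. The answer is the number of samples needed for interpolation, which is a phase-space volume, divided by $2^d\eta$. The constant $\eta$ depends only on the polar body of the base of the tube, and lies between its lattice packing density and its Cohn--Elkies bound. For a round tube, $\eta$ is the optimal sphere packing density in dimensions $8$ and $24$ and, by a recent result, in dimension $2$. In the first two cases every asymptotically optimal formula looks locally like the $E_8$ or the Leech lattice. For arbitrary weights, we prove that the full Gaussian saving $2^d$ is attained if and only if the polar body tiles space, and that negative weights strictly lower the cost in dimensions $8$ and $24$. Consequences for product Gauss--Hermite and double exponential formulas are also discussed.
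\end{abstract}

\section{Introduction}\label{sec:intro}
Integrals over $\R^d$ with analytic and rapidly decaying integrands arise as Gaussian expectations in physics, statistics and uncertainty quantification, and from integrals over bounded domains after a change of variables. They are usually computed by taking products of one of two univariate rules:
\begin{itemize}
\item Gauss--Hermite quadrature, which has the highest possible degree of polynomial exactness.
\item The truncated trapezoidal rule, which underlies the double exponential formula \cite{TM,Sugihara}.
\end{itemize}
Both have positive weights, and both exploit the fact that integration in one variable needs half as many samples as interpolation.

It is natural to ask how far such formulas are from the best possible ones. For functions analytic in the strip $|\Im(z)|\le\rho$ and subject to explicit conditions at infinity, Wang and Zhang \cite{WZ} proved that Hermite interpolation converges like $\e^{-\rho\sqrt{2n}}$, up to an algebraic factor, and Gauss--Hermite quadrature at the doubled rate $\e^{-2\rho\sqrt{2n}}$. As they point out, this is not optimal: truncated trapezoidal and Gauss--Legendre rules achieve $\exp(-Cn^{2/3})$ \cite{Sugihara,Trefethen}. Lower bounds are given in \cite{Sugihara,GKT}, Hu and Yu \cite{HY} recovered the power $2/3$ by scaling the Hermite nodes, and nodes of variable density were designed by potential theory in \cite{TOS}. In several variables, there are upper bounds for lattice and product rules \cite{SO,NN}, and results on exponential convergence in Hermite spaces \cite{IKLP}. These works do not identify the best formulas, and they leave open what becomes of Gauss's factor $2$ when $d\ge2$.

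In this paper we answer both questions for formulas with positive weights. Consider the functions that are analytic in a tube $\R^d+\ii\intr B$ and bounded there by $\e^{-Q(\Re z)}$, and let $K$ be the polar body of $B$. We show that interpolation with accuracy $\e^{-E}$ needs asymptotically $V(E)$ samples, where $V(E)$ is an explicit volume. Our main result, Theorem~\ref{thm:main}, states that positive cubature with the same accuracy needs
\begin{equation}\label{eq:main}
N^+(E)\sim\frac{V(E)}{2^d\,\eta(K)},\qquad E\to\infty,
\end{equation}
nodes, where $\eta(K)$ is a packing-type constant. It is explicit for all space-filling $K$ and for balls in dimensions $2$, $8$ and $24$. For arbitrary weights, we prove that $V(E)/2^d$ nodes suffice asymptotically if and only if $K$ tiles space.

Links between cubature and discrete geometry have a long history. Sobolev related the best \emph{lattice} formulas to dense packings \cite{SV}, Yudin applied linear programming to spherical designs \cite{Yudin}, and Li, Sun and Xu built cubature formulas from tilings \cite{LSX}. Two recent papers are particularly close to ours. Cohen, Cohn and Viazovska \cite{CCV} proved that the $E_8$ and Leech lattices have the largest spectral gap among point processes of unit intensity, and Section~\ref{sec:flat} uses the same circle of ideas for weighted points. Huang \cite{Huang} passed from positive formulas of high polynomial degree to tangent measures, and obtained lower bounds from packing bounds and from the Lev--Matolcsi theorem \cite{LM}. Our lower bound also rests on local limits. The further ingredients needed here are a construction that matches the lower bound for every $K$, whatever the value of $\eta(K)$, and a multiplier that removes negative weights of uncontrolled size.

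The paper proceeds as follows. Section~\ref{sec:flat} introduces the constant $\eta(K)$. Sections~\ref{sec:interp} and~\ref{sec:cub} treat interpolation and cubature, respectively. Section~\ref{sec:ext} contains the comparison with product formulas and the local structure of optimal formulas, and Section~\ref{sec:concl} lists what remains open.

\section{Band-limited formulas and their densities}\label{sec:flat}
In this section, we study the local problem to which optimal cubature will be reduced. Let $K\subset\R^d$ be a convex body symmetric about the origin, let $U=(0,1)^d$, and put $\widehat g(\xi)=\int g(x)\e^{-2\pi\ii x\cdot\xi}\dd x$. Denote by $\mathcal S_K$ the space of Schwartz functions with $\supp\widehat g\subset\intr K$. Radon measures carry the vague topology, and tilings are always by translations.

Let $\mathcal M$ be the set of positive measures $\nu$ such that
\begin{equation}\label{eq:exact}
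\int g\dd\nu=\int g\dd x\qquad\text{for all }g\in\mathcal S_K .
\end{equation}
We define the least node density of such a formula, and its efficiency, by
\begin{equation}\label{eq:D}
D(K)=\inf_{\nu\in\mathcal M}\liminf_{R\to\infty}\frac{\#\big(\supp\nu\cap(-R/2,R/2)^d\big)}{R^d},
\qquad \eta(K)=\frac{\vol(K/2)}{D(K)} .
\end{equation}
If $\Lambda$ is a lattice whose dual $\Lambda^*$ meets $\intr K$ only at $0$, then $\det(\Lambda)\sum_{x\in\Lambda}\delta_x\in\mathcal M$ by Poisson summation. This formula has density $\det(\Lambda^*)$, and the condition on $\Lambda^*$ says that $K/2+\Lambda^*$ is a packing. Hence
\begin{equation}\label{eq:lattice}
\eta(K)\ge\delta_{\rm L}(K),
\end{equation}
where $\delta_{\rm L}(K)$ is the lattice packing density of $K$.

An \emph{invariant law} is a translation-invariant probability measure $P$ on $\mathcal M$. Its \emph{intensity} is $\lambda(P)=\Ex\,\#(\supp\nu\cap U)$.

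\begin{lemma}\label{lem:basic}
The following statements hold.
\begin{itemize}
\item[\rm(i)] The set $\mathcal M$ is compact, and there is $M_0$ such that $\nu(s+[0,1]^d)\le M_0$ for all $\nu\in\mathcal M$ and $s\in\R^d$.
\item[\rm(ii)] $D(K)$ is the minimum of $\lambda(P)$ over all invariant laws.
\item[\rm(iii)] For each $R>0$, some $\nu\in\mathcal M$ has at most $D(K)R^d$ support points in $RU$.
\end{itemize}
\end{lemma}
\begin{proof}
Squaring and dilating a band-limited function, we find $g_0\in\mathcal S_K$ with $g_0\ge0$ on $\R^d$ and $g_0\ge1$ on $[0,1]^d$. Applying \eqref{eq:exact} to its translates gives the bound in (i) with $M_0=\int g_0$. The set
\[
\mathcal B=\{\nu\ge0:\ \nu(s+U)\le M_0+1\text{ for all }s\in\R^d\}
\]
is compact and metrizable, and $\nu\mapsto\int g\dd\nu$ is continuous on it for each Schwartz function $g$. Thus $\mathcal M$ is a closed subset of $\mathcal B$.

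The count $\#(\supp\nu\cap U)$ is lower semicontinuous in $\nu$. So $\lambda$ is lower semicontinuous on the compact set of invariant laws and has a minimum $\lambda_0$, which is finite because of the lattice formulas. Under a minimizing law, the expected number of support points in a Borel set defines a translation-invariant measure, and so equals $\lambda_0$ times the volume. Fatou's lemma gives $D(K)\le\lambda_0$, and (iii) will follow from (ii).

Conversely, let $\nu\in\mathcal M$, and let $R_i\to\infty$ realize the lower limit in \eqref{eq:D}. Translate $\nu$ by a uniformly distributed vector $-x$ with $x+U\subset(-R_i/2,R_i/2)^d$. The expected count in $U$ is at most $(R_i-1)^{-d}$ times the count of $\nu$ in the large cube. Any limit of these laws is invariant, and its intensity does not exceed the lower limit in \eqref{eq:D}. Hence $\lambda_0\le D(K)$.
\end{proof}

Call $h$ \emph{admissible} if it is real, continuous and integrable, $h\le0$ outside $K$, $\widehat h\ge0$ and $\widehat h(0)>0$. The Cohn--Elkies bound \cite{CE} for the packing density of $K$ is
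\[
\delta_{\rm LP}(K)=\vol(K/2)\,\inf_h\,h(0)/\widehat h(0).
\]

\begin{lemma}\label{lem:LP}
If $h$ is admissible and $P$ is an invariant law, then $\lambda(P)\ge\widehat h(0)/h(0)$. In the case of equality, almost surely $\widehat h(x-y)=0$ for all distinct $x,y\in\supp\nu$.
\end{lemma}
\begin{proof}
We may assume that $\lambda=\lambda(P)<\infty$, so that $\supp\nu$ is almost surely locally finite. The mean of $\nu$ is translation-invariant and satisfies \eqref{eq:exact}, so it is Lebesgue measure. Define a positive measure $\sigma$ by
\[
\int\varphi\dd\sigma=\Ex\int_{[0,1)^d}\int_{\R^d}\varphi(y-x)\dd\nu(y)\dd\nu(x).
\]
It is an average of translates of elements of $\mathcal M$, so $\widehat\sigma=\delta_0$ in $\intr K$. By invariance,
\[
\iint\varphi(x)\overline{\varphi(x+s)}\dd x\dd\sigma(s)=\Ex\Big|\int\varphi\dd\nu\Big|^2\ge0
\]
for test functions $\varphi$. By the Bochner--Schwartz theorem, $\widehat\sigma$ is a positive measure. For an admissible Schwartz function $h$, it follows that
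\begin{equation}\label{eq:LP}
\int\widehat h\dd\sigma=\int h\dd\widehat\sigma\le h(0).
\end{equation}

A general admissible $h$ is approximated by $h_k(\xi)=\big((h\beta_k)*\beta_k'\big)((1+1/k)\xi)$. Here $\beta_k,\beta'_k\in C_c^\infty$ are nonnegative and positive definite, $\beta_k\le1$ tends to $1$ locally uniformly, and $\beta_k'$ has integral $1$ and support in $K/k$. For large $k$ the $h_k$ are admissible, and they tend to $h$ in $L^1$ and at $0$. Fatou's lemma therefore gives $\int\widehat h\dd\sigma\le h(0)$ in general.

Finally, by the Cauchy--Schwarz inequality,
\[
\sigma(\{0\})=\Ex\sum_{x\in[0,1)^d}\nu(\{x\})^2\ge\frac{\big(\Ex\,\nu([0,1)^d)\big)^2}{\lambda}=\frac1\lambda .
\]
Thus $\widehat h(0)/\lambda+\int_{s\ne0}\widehat h\dd\sigma\le h(0)$, which proves both assertions.
\end{proof}

For $d=8$ or $24$, let $\mathcal L$ be the set of measures $\sum_{x\in\Lambda}\delta_x$, where $\Lambda$ is the image of the $E_8$ or the Leech lattice under an isometry of $\R^d$. Let $r_8=\sqrt2$ and $r_{24}=2$ be the minimal distances of these lattices.

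\begin{theorem}\label{thm:eta}
We have $\delta_{\rm L}(K)\le\eta(K)\le\delta_{\rm LP}(K)\le1$. Moreover:
\begin{itemize}
\item[\rm(i)] $\eta(K)=1$ if and only if $K$ tiles $\R^d$.
\item[\rm(ii)] If $K$ is a ball, then $\eta(K)=\pi/(2\sqrt3)$, $\pi^4/384$ and $\pi^{12}/12!$ for $d=2$, $8$ and $24$, respectively.
\item[\rm(iii)] If $d\in\{8,24\}$ and $K$ is the ball of radius $r_d$, then every invariant law of intensity $D(K)=1$ is carried by $\mathcal L$.
\end{itemize}
\end{theorem}
\begin{proof}
The inequalities follow from \eqref{eq:lattice}, Lemmas~\ref{lem:basic} and~\ref{lem:LP}, and the choice $h=\mathbf 1_{K/2}*\mathbf 1_{K/2}$.

A convex body that tiles also admits a lattice tiling \cite{McMullen}, and then $\eta(K)=1$. Conversely, if $\eta(K)=1$, then a minimizing law gives equality in Lemma~\ref{lem:LP} for this $h$. So there is $\nu\in\mathcal M$ with locally finite support for which the exponentials $\e^{2\pi\ii x\cdot\xi}$, $x\in\supp\nu$, are orthogonal in $L^2(K/2)$. By \eqref{eq:exact}, we have $\int|\widehat u|^2\dd\nu=\|u\|_2^2$ for $u\in C_c^\infty(\intr K/2)$. This extends by continuity to all $u\in L^2(K/2)$, so the exponentials are also complete. A convex body with an orthogonal basis of exponentials tiles, by the theorem of Lev and Matolcsi \cite{LM}. This proves (i).

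For balls, the equality $\delta_{\rm LP}=\delta_{\rm L}$ is proved in \cite{Viazovska} for $d=8$, in \cite{CKMRV} for $d=24$, and in \cite{planar} for $d=2$. This gives (ii).

For (iii), the admissible functions of \cite[Theorem~3]{Viazovska} and \cite[Section~4 and Appendix~A]{CKMRV} satisfy $h(0)=\widehat h(0)=1$, and $\widehat h(x)$ vanishes only if $|x|^2\in2\Z$ and $|x|\ge r_d$. By Lemma~\ref{lem:LP}, almost surely all differences of distinct support points have these two properties. After a translation, $\supp\nu$ contains $0$, and by polarization it generates an even integral lattice $\Lambda$. As $\supp\nu$ has lower density at least $D(K)=1$, this lattice has full rank and is unimodular. It has no nonzero vector $v$ with $|v|<r_d$, since otherwise $\supp\nu$ and $v+\supp\nu$ would be disjoint subsets of $\Lambda$, each of lower density at least $1$. Hence $\Lambda$ is the $E_8$ or the Leech lattice, with covering radius $1$ or $\sqrt2$ \cite{CS}. The distribution $\widehat\nu$ is $\Lambda$-periodic and equals $\delta_0$ in $\intr K$, and the translates of $\intr K$ by $\Lambda$ cover $\R^d$. Therefore $\widehat\nu$, and with it $\nu$, equals $\sum_{x\in\Lambda}\delta_x$.
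\end{proof}

\begin{remark}
For equal weights, the extremality and uniqueness of the two lattices are due to \cite{CCV}. Item (i) also follows from the theorem of Kolountzakis, Lev and Matolcsi \cite{KLM} that $\delta_{\rm LP}<1$ for convex bodies that do not tile. The planar value in (ii) relies on the recent computer-assisted preprint \cite{planar}. Without it, the numerical bound of \cite{CE} still gives $0.9068<\eta<0.9070$.
\end{remark}

\section{Convergence analysis of optimal interpolations}\label{sec:interp}
Let $B\subset\R^d$ be a convex body symmetric about the origin, and put $\|\xi\|=\max_{y\in B}\xi\cdot y$. From now on, $K=\{\xi:\|\xi\|\le1\}$ is the polar body of $B$, and $r_B=\max_{y\in B}|y|_\infty$. We consider the class
\begin{equation}\label{eq:class}
\mathcal F=\big\{f\text{ analytic in }\R^d+\ii\intr B:\ |f(x+\ii y)|\le\e^{-Q(x)}\big\}.
\end{equation}
The target accuracy is $\e^{-E}$ with $E\to\infty$. The function $Q$ is of one of two types, each with a length scale $X=X(E)$ and a profile $\tau$.
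\begin{itemize}
\item \emph{Single exponential decay.} $Q$ is continuous, positive away from $0$ and homogeneous of degree $\alpha>0$. Here $X=E^{1/\alpha}$ and $\tau=(1-Q)_+$.
\item \emph{Double exponential decay.} $Q(x)=a\sum_j\e^{\beta|x_j|}$ with $a>0$ and $0<\beta r_B<\pi/2$. Here $X=\beta^{-1}\log E$ and $\tau=\mathbf 1_{(-1,1)^d}$.
\end{itemize}
In both cases the set $\Omega=\{\tau>0\}$ is open and bounded, and
\begin{equation}\label{eq:profile}
Q(Xu)=(1-\tau(u))E+o(E)
\end{equation}
uniformly on compact subsets of $\Omega$. The relevant phase-space volume is
\begin{equation}\label{eq:V}
V(E)=\vol\{(x,\xi):\ Q(x)+2\pi\|\xi\|\le E\}\sim\vol(K)\Big(\frac{EX}{2\pi}\Big)^d\int\tau^d\dd u .
\end{equation}
It varies regularly, so that replacing $E$ by $(1-\eps)E$ changes it asymptotically by a factor $1-O(\eps)$. We call a quantity \emph{negligible} if it is $O(\e^{-ME})$ for every $M$.

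\subsection{Analytic windows}
Fix $\gamma>0$ with $\gamma r_B<\pi/2$, taking $\gamma>\beta$ in the double exponential case. Put $\omega=E/\log X$, so that $\omega\to\infty$ and $\omega=o(E)$. For a cube $C$ with sides parallel to the axes, define the entire functions
\[
\kappa(z)=c\prod_{j=1}^d\exp(-\omega\cosh\gamma z_j),\qquad \varphi_C(z)=\int_C\kappa(z-x)\dd x,
\]
where $c=\e^{O(\omega)}$ is chosen so that $\int_{\R^d}\kappa=1$. On $\R^d$ the windows $\varphi_C$ are positive, and they sum to $1$ over any tiling by cubes. If $C$ has side at least $1$ and $E$ is large, then $\varphi_C\ge2^{-d-1}$ on $C$.

Let $c_1=\frac14\cos(\gamma r_B)$. Since $\Re\cosh\gamma(x+\ii y)=\cosh\gamma x\cos\gamma y$, we have for $u\in\R^d$ and $y\in B$
\begin{equation}\label{eq:window}
\frac{|\kappa(u+\ii y)|}{\kappa(0)}\le\exp\big(o(E)-2c_1\omega\e^{\gamma|u|_\infty}\big),\qquad
|\varphi_C(u+\ii y)|\le\exp\big(o(E)-c_1\omega\e^{\gamma\dist_\infty(u,C)}\big).
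\end{equation}
In particular, $\varphi_C$ is negligible at distances $\ge\sqrt X-1$ from $C$.

\begin{lemma}\label{lem:window}
Let $\Omega_0\subset\Omega$ be compact and $\theta\in\{1/2,1\}$. Uniformly in $x\in X\Omega_0$, cubes $C\subset X\Omega_0$, $u\in\R^d$ and $y\in B$,
\[
\frac{|\kappa(u-x+\ii y)|}{\kappa(0)}\le\e^{Q(x)-Q(u)+o(E)},\qquad
|\varphi_C(u+\ii y)|\le\e^{\theta(\max_CQ-Q(u))+o(E)} .
\]
\end{lemma}
\begin{proof}
Put $r=|u-x|_\infty$. We claim that $Q(u)\le Q(x)+o(E)+c_1\omega\e^{\gamma r}$. In the single exponential case, this follows from homogeneity and uniform continuity if $r\le\sqrt X$. If $r>\sqrt X$, then $|u|=O(r^2)$ and $Q(u)=O(r^{2\alpha})=O(\e^{\gamma r})$. In the double exponential case, $Q(u)\le Q(x)\e^{\beta r}$ and $Q(x)=o(\omega)$.

The claim and \eqref{eq:window} give the two bounds with $\theta=1$. For $\theta=1/2$, take the geometric mean with the bound $|\varphi_C|\le\e^{o(E)}$.
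\end{proof}

The next lemma provides fooling functions.

\begin{lemma}\label{lem:fool}
Let $\theta\in\{1/2,1\}$ and $0<\eps<1$. There is $\eps'>0$ such that, for large $E$, there is a space $\mathcal G$ of entire functions with $\dim\mathcal G\ge(1-\eps)\theta^dV(E)$ and the following property. Every nonzero element of $\mathcal G$ has a multiple $g$ with $\|g\|_{L^2(\R^d)}\ge1$, $\|g\|_{L^\infty(\R^d)}\ge1$ and
\begin{equation}\label{eq:fool}
|g(x+\ii y)|\le\e^{\theta((1-\eps')E-Q(x))},\qquad x\in\R^d,\ y\in B .
\end{equation}
\end{lemma}
\begin{proof}
Choose finitely many disjoint closed cubes $J_i\subset\Omega$, a number $\eps'>0$, and numbers $0<\tau_i\le\min_{J_i}\tau-2\eps'$ such that $\sum_i\vol(J_i)\tau_i^d>(1-\eps)\int\tau^d$. Put $C_i=XJ_i$. Let $p_i$ range over the trigonometric polynomials with period cell $C_i$ and frequencies $\|k\|\le\theta\tau_iE/(2\pi)$, and let $\mathcal G$ consist of the sums $g=\sum_i\varphi_{C_i}p_i$. By \eqref{eq:V}, the tuples $(p_i)$ form a space of the required dimension.

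Normalize a nonzero tuple so that the largest root mean square of a $p_i$ over its cube $C_i$ equals $2^{d+2}$. Then $|p_i(x+\ii y)|\le\e^{\theta\tau_iE+o(E)}$ for all $i$, and \eqref{eq:fool} follows from Lemma~\ref{lem:window} and \eqref{eq:profile}. On the cube where the maximum is attained, the other terms of $g$ are negligible, because the cubes are separated by a distance comparable to $X$. So the root mean square of $g$ over that cube is at least $1$. This gives the two lower bounds and shows that $(p_i)\mapsto g$ is injective.
\end{proof}

For upper bounds, we cut $f$ into pieces that are nearly band-limited. Fix $0<\eps<1/2$, and tile $\R^d$ by cubes $C$ of side $X^{3/4}$. Let $C'$ be the concentric open cube of side $L=X^{3/4}+2\sqrt X$, and put
\[
q_C=\inf_{C'}Q,\qquad t_C=\frac{E-q_C}{2\pi},\qquad F_C=f\varphi_C .
\]
We \emph{retain} $C$ if $q_C\le(1-\eps)E$. The retained cubes lie within $O(X)$ of the origin and have $t_C\ge\eps E/(2\pi)$. Summing over them, we have
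\begin{equation}\label{eq:count}
\sum_C(t_CL)^d\le(1+o(1))\frac{V(E)}{\vol(K)} .
\end{equation}
Indeed, in the single exponential case the left side is a Riemann sum for part of the integral in \eqref{eq:V}. In the other case $t_C\le E/(2\pi)$, and the retained cubes lie in $(1+o(1))X[-1,1]^d$.

\begin{lemma}\label{lem:pieces}
The following statements hold uniformly for $f\in\mathcal F$ and retained cubes $C$.
\begin{itemize}
\item[\rm(i)] The $L^1$ and $L^\infty$ norms of $f-\sum_CF_C$ on $\R^d$ are at most $\e^{-(1-\eps)E+o(E)}$.
\item[\rm(ii)] On $\R^d\setminus C'$, the function $F_C$ and its derivatives up to order two are bounded by a negligible multiple of $(1+|x|)^{-d-1}$.
\item[\rm(iii)] $F_C$ is a Schwartz function, and $|\partial^j\widehat{F_C}(\xi)|\le\e^{-q_C-2\pi\|\xi\|+o(E)}$ for each fixed multi-index $j$.
\end{itemize}
\end{lemma}
\begin{proof}
On the set $\{Q>(1-\eps)E\}$, use $|f-\sum_CF_C|\le\e^{-Q}$ and the integrability of $\e^{-\delta Q}$ for every $\delta>0$. Any other point is at distance at least $\sqrt X$ from all discarded cubes, so their windows have a negligible sum there. This proves (i). Item (ii) and the Schwartz property follow from \eqref{eq:window} and Cauchy's estimates. Shifting the domain of integration to $\R^d+\ii y$, with $y\in\intr B$, gives
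\[
|\partial^j\widehat{F_C}(\xi)|\le\e^{2\pi y\cdot\xi}\int\big|(2\pi(x+\ii y))^jF_C(x+\ii y)\big|\dd x\le\e^{2\pi y\cdot\xi-q_C+o(E)} .
\]
Taking the infimum over $y$ yields (iii).
\end{proof}

\subsection{The number of samples}
Let $N^{\rm int}(E)$ be the least $N$ for which there are points $x_j\in\R^d$ and functions $u_j$ with $\|f-\sum_{j=1}^Nf(x_j)u_j\|_{L^\infty(\R^d)}\le\e^{-E}$ for all $f\in\mathcal F$.

\begin{theorem}\label{thm:interp}
As $E\to\infty$, we have $N^{\rm int}(E)\sim V(E)$.
\end{theorem}
\begin{proof}
Apply Lemma~\ref{lem:fool} with $\theta=1$. If $N<\dim\mathcal G$, then some normalized $g\in\mathcal G$ vanishes at all the points. The function $\e^{-(1-\eps')E}g\in\mathcal F$ then has error greater than $\e^{-E}$. This is the lower bound.

For the upper bound, periodize $F_C$ with period $L$ in each variable. The Fourier coefficients are $L^{-d}\widehat{F_C}(k)$, $k\in L^{-1}\Z^d$. By Lemma~\ref{lem:pieces}, the partial sum over $\|k\|\le t_C$, multiplied by $\mathbf 1_{C'}$, differs from $F_C$ by at most $\e^{-E+o(E)}$ on $\R^d$. Thus every $f\in\mathcal F$ lies within uniform distance $\e^{-(1-\eps)E+o(E)}$ of a fixed space $Y$ of bounded functions. By \eqref{eq:count}, $\dim Y\le(1+o(1))V(E)$.

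Choose $\dim Y$ points at which the modulus of the interpolation determinant of $Y$ is at least half its supremum. The cardinal functions are then bounded by $2$. So interpolation increases the distance to $Y$ by a factor of at most $1+2\dim Y=\e^{o(E)}$. Hence $N^{\rm int}((1-2\eps)E)\le(1+o(1))V(E)$, and we let $\eps\to0$.
\end{proof}

\begin{remark}
Counting degrees of freedom by a phase-space volume is in the spirit of Landau's density theorem \cite{Landau}. The lower bound holds for any $N$ linear measurements, and hence also for Hermite projections with any scaling.
\end{remark}

\section{Convergence analysis of optimal cubature}\label{sec:cub}
A cubature formula $A(f)=\sum_{j=1}^Nw_jf(x_j)$ has distinct nodes $x_j\in\R^d$ and nonzero real weights. Its \emph{error} is $\sup_{f\in\mathcal F}|\int_{\R^d}f-A(f)|$. Let $N(E)$ be the least number of nodes of a formula with error at most $\e^{-E}$, and let $N^+(E)$ be the same number for formulas with positive weights.

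\subsection{Formulas with positive weights}
We begin with the lower bound. It allows a small number of negative weights of arbitrary size, which will matter in Section~\ref{sec:signed}.

\begin{lemma}\label{lem:blowup}
Let $E\to\infty$ along a sequence. Let $A_E$ be formulas with $N_E$ nodes and error at most $\e^{-E}$, and suppose that the number $n_E$ of negative weights is $o(V(E))$. Then
\[
\liminf\frac{N_E}{V(E)}\ge\frac{D(K)}{\vol(K)}=\frac1{2^d\eta(K)} .
\]
\end{lemma}
\begin{proof}
Passing to a subsequence, we may assume that $N_E/V(E)$ has a finite limit $\ell$.

\emph{Step 1: removing the negative weights.} Let $\Pi$ be a cube of side comparable to $X$ that contains the $3$-neighborhood of $X\Omega$ in the maximum norm. Since $n_E=o((EX)^d)$, we can choose $W=o(E)$ with $WX\to\infty$ and $n_E=o((WX)^d)$. The trigonometric polynomials with period cell $\Pi$ and frequencies $\|k\|\le W/2$ form a space of dimension $m\asymp(WX)^d$. Let $p_1,\dots,p_l$ be an orthonormal basis, for the normalized measure on $\Pi$, of the subspace vanishing at all nodes with negative weight. Then $l\ge m-n_E$. Put
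\[
\Psi=\frac1m\sum_{i=1}^l|p_i|^2\quad\text{on }\R^d .
\]
For an orthonormal basis of the whole space, this sum would be identically $1$. Therefore
\begin{equation}\label{eq:Psi}
0\le\Psi\le1,\qquad \frac1{\vol(\Pi)}\int_\Pi(1-\Psi)\le\frac{n_E}m\to0,\qquad w_j\Psi(x_j)\ge0\ \text{ for all }j .
\end{equation}
Moreover, $\Psi$ is a trigonometric polynomial with frequencies $\|k\|\le W$ and coefficients bounded by $1$. So $|\Psi|\le\e^{o(E)}$ in the tube.

\emph{Step 2: magnifying at a random point.} For $k\in\Z^d$, put $t_k=E\tau(k/X)/(2\pi)$, and let $Z=\sum_kt_k^d\sim V(E)/\vol(K)$. Draw $k$ with probability $t_k^d/Z$, draw $x$ uniformly from $k+[0,1)^d$, and write $t=t_k$. Consider the random positive measure
\begin{equation}\label{eq:nuE}
\nu_E=t^d\sum_jw_j\Psi(x_j)\,\delta_{t(x_j-x)} .
\end{equation}
The event $k/X\in\Omega_0$ has probability as close to $1$ as we wish for large $E$, if $\Omega_0$ is a large compact subset of $\Omega$. On this event $t\asymp E$, and $Q(x)=E-2\pi t+o(E)$ by \eqref{eq:profile}. Also, the function $\kappa_t(s)=\kappa(s/t)/\kappa(0)\le1$ tends to $1$ locally uniformly.

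Let $g\in\mathcal S_K$, and choose $\eps>0$ with $\supp\widehat g\subset(1-\eps)K$. Put
\[
f(z)=t^dg(t(z-x))\,\Psi(z)\,\kappa(z-x)/\kappa(0).
\]
In the tube we have $|g(t(z-x))|\le\|\widehat g\|_1\e^{2\pi(1-\eps)t}$. On the event $k/X\in\Omega_0$, Lemma~\ref{lem:window} thus gives $|f(u+\ii y)|\e^{Q(u)}\le\|\widehat g\|_1\e^{E-2\pi\eps t+o(E)}$. Applying $A_E$ to $f$, we obtain
\begin{equation}\label{eq:almost}
\Big|\int g\kappa_t\dd\nu_E-\int g(s)\kappa_t(s)\Psi(x+s/t)\dd s\Big|\le\|\widehat g\|_1\e^{-2\pi\eps t+o(E)},
\end{equation}
where the term $o(E)$ does not depend on $g$.

\emph{Step 3: the limit is exact.} Let $g_0$ and $\mathcal B$ be as in the proof of Lemma~\ref{lem:basic}. By \eqref{eq:almost} for all translates of $g_0$, we have $\kappa_t\nu_E\in\mathcal B$ with probability tending to $1$. Along a subsequence, $\kappa_t\nu_E$ therefore converges in law to some $P$ on $\mathcal B$, and so does $\nu_E$.

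Fix $s\in\R^d$. On the event $k/X\in\Omega_0$ we have $|s|/t\le1$ for large $E$, so the point $x+s/t$ lies in $\Pi$ and has density $O(X^{-d})$. By \eqref{eq:Psi}, the expectation of $1-\Psi(x+s/t)$ on this event tends to $0$. Dominated convergence and \eqref{eq:almost} now show that $\int g\kappa_t\dd\nu_E\to\int g$ in probability. Thus $\int g\dd\nu=\int g$ holds $P$-almost surely. Using a countable dense subset of $\mathcal S_K$, we conclude that $P$ is carried by $\mathcal M$.

\emph{Step 4: invariance and intensity.} Replacing $x$ by $x+s/t$ translates $\nu_E$ by $-s$. Since $t\to\infty$ in probability, this changes the law of $(k,x)$ by $o(1)$ in total variation. Hence $P$ is invariant.

The event $G=\{x+U/t\subset k+[0,1)^d\}$ has probability tending to $1$. If $N_{E,k}$ is the number of nodes in $k+[0,1)^d$, then
\[
\Ex\big[\mathbf 1_G\,\#(\supp\nu_E\cap U)\big]\le\sum_{k:\,t_k>0}\frac{t_k^d}Z\cdot\frac{N_{E,k}}{t_k^d}\le\frac{N_E}Z .
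\]
By lower semicontinuity of the count,
\begin{equation}\label{eq:intensity}
\lambda(P)\le\ell\vol(K).
\end{equation}
Since $\lambda(P)\ge D(K)$ by Lemma~\ref{lem:basic}, the proof is complete.
\end{proof}

We can now prove our main result.

\begin{theorem}\label{thm:main}
For every dimension $d$, every symmetric convex body $B$ and both types of decay,
\[
N^+(E)\sim\frac{V(E)}{2^d\eta(K)}\sim\frac{N^{\rm int}(E)}{2^d\eta(K)},\qquad E\to\infty .
\]
\end{theorem}
\begin{proof}
In view of Lemma~\ref{lem:blowup} and Theorem~\ref{thm:interp}, only the upper bound remains. Fix $0<\eps<1/2$. For a retained cube $C$, write $t=t_C$ and $C'=a_C+LU$. By Lemma~\ref{lem:basic}, there is $\nu\in\mathcal M$ with at most $D(K)(tL)^d$ support points in $tLU$. Let $\mu_C$ be the image of $t^{-d}\nu$ under $s\mapsto a_C+s/t$. It integrates $\mathcal S_{tK}$ exactly, and for large $E$ its mass on unit cubes is at most $2^dM_0$. Define
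\begin{equation}\label{eq:rule}
A(f)=\sum_{C\text{ retained}}\int_{C'}f\varphi_C\dd\mu_C .
\end{equation}
This is a formula with positive weights. By \eqref{eq:count}, it has at most $(1+o(1))D(K)V(E)/\vol(K)$ nodes.

Choose $\chi\in C_c^\infty(\intr K)$ with $\chi=1$ on $(1-\eps)K$. Split $F_C=G+H$, where $\widehat G(\xi)=\chi(\xi/t)\widehat{F_C}(\xi)$. Then
\[
\int G\dd\mu_C=\int G\dd x=\int F_C\dd x .
\]
The transform $\widehat H$ vanishes for $\|\xi\|\le(1-\eps)t$, and $q_C+2\pi(1-\eps)t\ge(1-\eps)E$. By Lemma~\ref{lem:pieces}(iii), the derivatives up to order $d+1$ of $\widehat H$ and of $|\xi|^2\widehat H$ have $L^1$ norms at most $\e^{-(1-\eps)E+o(E)}$. Hence
\begin{equation}\label{eq:H}
|H(x)|+|\Delta H(x)|\le(1+|x|)^{-d-1}\e^{-(1-\eps)E+o(E)} .
\end{equation}
It follows that $|\int F_C\dd\mu_C-\int F_C\dd x|\le\e^{-(1-\eps)E+o(E)}$. By Lemma~\ref{lem:pieces}(ii), restricting $\mu_C$ to $C'$ has a negligible effect.

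Summing over the $O(X^{d/4})$ retained cubes and using Lemma~\ref{lem:pieces}(i), we see that \eqref{eq:rule} has error at most $\e^{-(1-2\eps)E}$ for large $E$. Letting $\eps\to0$ completes the proof.
\end{proof}

\begin{remark}
Whenever $\eta(K)=\delta_{\rm L}(K)$, as in all the explicit cases of Theorem~\ref{thm:eta}, the formula \eqref{eq:rule} can be written down. On each cube it is the trapezoidal rule on the dual of a densest packing lattice, with mesh width proportional to $1/(E-q_C)$, multiplied by a window. For single exponential decay, the theorem says that the least error of a positive formula with $N$ nodes is
\[
\exp\Big(-(1+o(1))\big(2^d\eta(K)N/V(1)\big)^{\frac{\alpha}{d(\alpha+1)}}\Big).
\]
\end{remark}

\begin{remark}
For a ball in high dimension, Theorem~\ref{thm:eta} and the packing bounds of \cite{Klartag,CZ} give $cd^2\le2^d\eta\le2^{(0.401+o(1))d}$. Thus the saving of positive cubature over interpolation is unbounded in $d$, but exponentially smaller than $2^d$.
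\end{remark}

\subsection{Formulas with arbitrary weights}\label{sec:signed}
We now drop positivity. No bound on the size of the weights is assumed.

\begin{theorem}\label{thm:signed}
The following statements hold as $E\to\infty$.
\begin{itemize}
\item[\rm(i)] Every formula with error at most $\e^{-E}$ has at least $(1-o(1))2^{-d}V(E)$ positive weights.
\item[\rm(ii)] If $K$ tiles $\R^d$, then $N(E)\sim N^+(E)\sim2^{-d}V(E)$.
\item[\rm(iii)] If $K$ does not tile $\R^d$, then $\liminf N(E)/V(E)>2^{-d}$.
\item[\rm(iv)] If $K$ is a ball, then $\limsup N(E)/N^+(E)$ is at most $5/8$ for $d=8$, and at most $26(2/3)^{12}<0.21$ for $d=24$.
\end{itemize}
\end{theorem}
\begin{proof}
Apply Lemma~\ref{lem:fool} with $\theta=1/2$. If a formula $A$ has fewer than $\dim\mathcal G$ positive weights, then some normalized $g\in\mathcal G$ vanishes at the corresponding nodes. The function $f(z)=\e^{-(1-\eps')E}g(z)\overline{g(\bar z)}$ belongs to $\mathcal F$ and satisfies $A(f)\le0$, while $\int f\ge\e^{-(1-\eps')E}>\e^{-E}$. This proves (i). Item (ii) follows from (i) and Theorems~\ref{thm:eta} and~\ref{thm:main}.

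Suppose that $N(E)/V(E)\to2^{-d}$ along a sequence. By (i), the optimal formulas have only $o(V(E))$ negative weights. Lemma~\ref{lem:blowup} then gives $\eta(K)\ge1$, so $K$ tiles by Theorem~\ref{thm:eta}. This proves (iii).

For (iv), let $K$ have radius $R$. Let $\Lambda^*$ be the $E_8$ or the Leech lattice, scaled so that its \emph{second} shell has radius $R$. Its first shell has radius $r=R/\sqrt2$ or $r=R\sqrt{2/3}$, and $\det(\Lambda^*)=(r/R)^dD(K)$. The multiplier $1-|\xi|^2/r^2$ vanishes on the first shell. By Poisson summation,
\[
\det(\Lambda)\sum_{x\in\Lambda}\Big(g(x)+\frac{\Delta g(x)}{(2\pi r)^2}\Big)=\int g\dd x,\qquad g\in\mathcal S_K .
\]
In \eqref{eq:rule}, take $\nu=\det(\Lambda)\sum_{x\in\Lambda}\delta_x$ and replace $F_C$ by $F_C+(2\pi rt_C)^{-2}\Delta F_C$. The error estimate is unchanged, by \eqref{eq:H} and Lemma~\ref{lem:pieces}(ii). The number of lattice points used is at most $(1+o(1))(r/R)^dN^+(E)$.

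Let $v_0,\dots,v_d$ be the vertices of a regular simplex inscribed in the unit sphere. Then
\[
\Delta F_C(x)=\lim_{\delta\to0}\frac{2d}{(d+1)\delta^2}\sum_{i=0}^d\big(F_C(x+\delta v_i)-F_C(x)\big),
\]
and for fixed $E$ the limit is uniform in $f\in\mathcal F$ by Cauchy's estimates. So each lattice point can be replaced by $d+2$ nodes, at an arbitrarily small cost in accuracy. It remains to note that $(d+2)(r/R)^d$ equals $5/8$ for $d=8$ and $26(2/3)^{12}$ for $d=24$.
\end{proof}

\begin{remark}
Since $\mathcal F$ is convex and balanced, adaptive and nonlinear algorithms have no advantage over linear formulas \cite{NW}. Hence (ii) and (iii) apply to all deterministic algorithms that use values at real points. Squared fooling functions, as in (i), are standard; see \cite{Sugihara,GKT}. Derivative corrections of the trapezoidal rule are also classical in one variable \cite{Kress}. Item (iv) shows that positivity cannot be dropped from Theorem~\ref{thm:main}. By Lemma~\ref{lem:blowup}, however, any formula that beats \eqref{eq:main} by a constant factor must have a fixed proportion of negative weights.
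\end{remark}

\section{Extensions}\label{sec:ext}
In this section, we compare the optimum with the formulas in common use, and then describe the optimal formulas themselves.

\subsection{Gauss--Hermite and double exponential formulas}
Let $Q(x)=|x|^2$, and let $B$ be the ball of radius $\rho$. Up to a factor $\e^{\rho^2}$ in the norm, $\mathcal F$ consists of the functions $u(z)\e^{-z\cdot z}$ with $u$ analytic and bounded by $1$ in the tube $|\Im(z)|<\rho$. This is the multivariate counterpart of the Gauss--Hermite problem of \cite{WZ}. Evaluating \eqref{eq:V}, we obtain from Theorem~\ref{thm:main} that
\begin{equation}\label{eq:gauss}
N^+(E)\sim D_d\,\frac{\pi^{d/2}\,d!}{(2\pi\rho)^d\,\Gamma(1+3d/2)}\,E^{3d/2},
\end{equation}
where $D_d$ is the constant \eqref{eq:D} of the unit ball. The rate $\e^{-2\rho\sqrt{2n}}$ corresponds instead to $(E^2/(8\rho^2))^d$ nodes for the product Gauss--Hermite formula. Scaling can correct the power of $E$ \cite{HY}, but the constant of any product formula is restricted as follows.

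\begin{corollary}\label{cor:product}
For this class, every formula with error at most $\e^{-E}$ whose nodes form a Cartesian product has at least
\[
N^{\rm prod}(E)=(1-o(1))\Big(\frac{2E^{3/2}}{3\pi\rho}\Big)^d
\]
nodes. This includes product Gauss--Hermite formulas with any scaling factors.
\end{corollary}
\begin{proof}
Apply the formula to $f_1(z_1)\exp(-\rho^2-z_2^2-\dots-z_d^2)$, where $f_1$ belongs to the univariate class. This yields a univariate formula with error $O(\e^{-E})$, whose nodes are among the first coordinates of the given ones. By Theorem~\ref{thm:signed}(i) with $d=1$, there are at least $(1-o(1))2E^{3/2}/(3\pi\rho)$ such coordinates. The same holds in each direction.
\end{proof}

Table~\ref{tab:constants} lists the resulting constants.

\begin{table}[ht]
\centering
\begin{tabular}{ccccc}
\toprule
$d$ & lattice & $D_d$ & $\lim N^{\rm int}/N^+=2^d\eta$ & $\lim N^{\rm prod}/N^+$\\
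\midrule
$1$ & $\Z$ & $1$ & $2$ & $1$\\
$2$ & hexagonal & $\sqrt3/2$ & $3.63$ & $1.96$\\
$8$ & $E_8$ & $2^{-4}$ & $64.9$ & $1.9\times10^4$\\
$24$ & Leech & $2^{-24}$ & $3.24\times10^4$ & $1.1\times10^{22}$\\
\bottomrule
\end{tabular}
\caption{Constants for Gaussian integrals of functions analytic in a round tube. The last two columns are rounded.}\label{tab:constants}
\end{table}

Next, let the decay be double exponential and $B=[-\rho,\rho]^d$, so that $K$ is a cross-polytope. The univariate double exponential formula uses about $n=EX/(\pi\rho)$ nodes, and \eqref{eq:V} gives $2^{-d}V(E)\sim n^d/d!$. For $d=2$ the body $K$ tiles, so $N(E)\sim n^2/2$: the product formula uses asymptotically twice as many nodes as the best algorithm. For $d=3$ the octahedron does not tile, and has lattice packing density $18/19$ \cite{Minkowski}. Hence
\[
\frac16<\liminf\frac{N(E)}{n^3}\le\lim\frac{N^+(E)}{n^3}\le\frac{19}{108} .
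\]

\subsection{The local structure of optimal formulas}
The construction \eqref{eq:rule} imposes a lattice structure by hand. In dimensions $8$ and $24$, optimality forces it. After a dilation of the variables, a round tube may be assumed to have radius $1/r_d$, so that $K$ has radius $r_d$.

\begin{theorem}\label{thm:crystal}
Let $d\in\{8,24\}$, and let $B$ be the ball of radius $1/r_d$. Let $A_E$ be formulas with positive weights, error at most $\e^{-E}$ and $(1+o(1))N^+(E)$ nodes. Put $t(x)=E\tau(x/X)/(2\pi)$. Then, for every vague neighborhood $\mathcal U$ of $\mathcal L$, the proportion of points $x\in X\Omega$ for which
\[
t(x)^d\sum_jw_j\,\delta_{t(x)(x_j-x)}\in\mathcal U
\]
tends to $1$ as $E\to\infty$.
\end{theorem}
\begin{proof}
There are no negative weights, so $\Psi\equiv1$ in \eqref{eq:nuE}. By Theorem~\ref{thm:main} and \eqref{eq:intensity}, every limit law of $\nu_E$ is invariant and has intensity $D(K)$. It is therefore carried by $\mathcal L$, by Theorem~\ref{thm:eta}(iii). Since $t(x)/t_k\to1$ in probability, the same is true with $t(x)$ in place of $t_k$. So the displayed measure lies in $\mathcal U$ with probability tending to $1$. For each compact $\Omega_0\subset\Omega$, the density of the random point $x$ on $X\Omega_0$ is at least a positive multiple of $X^{-d}$. Exhausting $\Omega$ by such sets gives the assertion.
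\end{proof}

Thus, near most points, the weight of an optimal formula concentrates on a copy of the $E_8$ or the Leech lattice scaled by $1/t(x)$, and is shared equally among its sites.

\section{Conclusion}\label{sec:concl}
We have found the leading asymptotics of the cost of positive cubature for analytic functions on $\R^d$. Gauss's factor $2$ becomes $2^d\eta(K)$ in several variables. For round tubes in dimensions $2$, $8$ and $24$, the constant $\eta(K)$ is the optimal sphere packing density. Even with arbitrary weights, the factor $2^d$ is reached precisely when $K$ tiles space.

Two problems are not settled here. First, for most bodies, including the ball in $\R^3$, we only bound $\eta(K)$ between $\delta_{\rm L}(K)$ and $\delta_{\rm LP}(K)$. Second, for arbitrary weights and bodies that do not tile, we have neither determined the limit of $N(E)/V(E)$ nor shown that it exists. In particular, we do not know whether negative weights can improve on the hexagonal formula in the plane.

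\end{document}
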